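\documentclass[12pt]{article}
\usepackage{mathtools,amssymb,amsthm,fullpage,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\PW}{\mathrm{PW}}
\newcommand{\jb}[1]{\langle #1\rangle}
\let\eps\varepsilon
\let\phi\varphi
\let\leq\leqslant
\let\geq\geqslant
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rge}{ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
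\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}
\setenumerate[1]{nolistsep}

\begin{document}

\title{Rayleigh scattering and radiative transfer\\ at arbitrary contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study waves of unit wavelength in a random medium with correlation length $\eps$. Neither the contrast nor the density of the heterogeneities is assumed to be small. We show that a deterministic dispersive description is valid for all times $o(\eps^{-d})$. On the time scale $\eps^{-d}$ the mean field decays at Rayleigh's rate, and the averaged Wigner distribution converges to the solution of a radiative transfer equation. The results apply to the acoustic wave equation in every dimension $d\geq2$ and to Maxwell's equations in statistically isotropic media. The proof uses the block matrix representation behind nonlocal $H$-convergence in order to replace the strongly random local material law by a weakly random nonlocal one.
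\end{abstract}

\section{Introduction}

A wave in a medium that varies on a scale $\eps$ far below the wavelength behaves, for some time, as if the medium were homogeneous. A model case is
\begin{equation}\label{eq:wave}
 \varrho(x/\eps)\,\partial_t^2u=\dive a(x/\eps)\grad u\quad\text{in }\R^d,
\end{equation}
where $\varrho$ and $a$ are stationary random fields, bounded and uniformly positive. Maxwell's equations with a random permittivity are another. On bounded time intervals the solutions converge to those of an equation with constant coefficients. One then asks for how long a deterministic description remains valid, and what replaces it afterwards.

The expected answer goes back to Rayleigh \cite{Ray}. A wave with wave vector $\xi$ should lose energy by scattering at a rate proportional to $\eps^d|\xi|^{d+1}$. For $d=3$ this is the fourth power law that explains the colour of the sky. The scattered energy should obey an equation of radiative transfer, see \cite{Cha,RPK}. The problem treated here is to derive these statements from the wave equation.

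Rigorous results approach the problem from two sides. Long-time homogenisation of random wave equations has been developed by Benoit and Gloria \cite{BG} and by Duerinckx, Gloria and Ruf \cite{DGR}. It rests on higher order correctors. Only those of order less than $d/2$ are stationary, and the expansions do not reach beyond times of order $\eps^{-d/2}$. This is the square root of the time at which scattering becomes visible.

On the other side, kinetic equations have been derived in the presence of a small parameter in the disorder. For the Schr\"odinger equation we refer to Spohn \cite{Spo} and Erd\H{o}s and Yau \cite{EY} for weak potentials, and to Eng and Erd\H{o}s \cite{EE} for dilute scatterers. For classical waves, Lukkarinen and Spohn \cite{LS} treated harmonic lattices with weakly random masses, and Butz \cite{But} a weakly random scalar wave equation in the continuum. Equation \eqref{eq:wave} has no such parameter. Its disorder is of order one and sits in the principal part, so that the local field differs from the incident one by a quantity of order one. For this regime there are formal theories, see e.g.~\cite{TK}, but we are not aware of a proof of Rayleigh's law or of the transfer equation.

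The aim of this article is to prove both. Theorem~\ref{thm:A} describes the mean field, and the error of any deterministic approximation, up to arbitrary multiples of the time $\eps^{-d}$. Theorem~\ref{thm:B} gives the radiative transfer equation, including polarisation.

We start from an idea of Waurick \cite{W}. He admits nonlocal operators as coefficients and encodes a coefficient by the four Schur complement expressions associated with a Helmholtz decomposition \cite[Theorem 4.1]{W}. The same expressions govern the homogenisation of Maxwell's equations \cite[Section 7]{W}. We shall form them only for the frequencies well above that of the wave. The outcome is an exact equation for the low frequencies, with a nonlocal material law. This law has the same ellipticity bounds as the original one, but its random part is locally of size $\eps^{d/2}$. The passage to nonlocal coefficients thus produces the missing small parameter.

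The article is organised as follows. Section~\ref{sec:set} contains the setting and the main theorems.

In Section~\ref{sec:law} we construct the nonlocal law. The elimination is a relative of the smooth Feshbach map \cite{BCFS}. The first fluctuation bound is the argument of Naddaf and Spencer \cite{NS}. For static elliptic problems, the scaling $\eps^{d/2}$ and the limiting covariance are well known, see \cite{GO,AKM,DGO}. We give a direct proof of the version needed here.

In Section~\ref{sec:dyson} we derive a self-consistent equation for averaged resolvents. Here we adapt the strategy of Black, Drogin and Hern\'andez \cite{BDH} for the Anderson model: restriction type bounds just short of the kinetic scale yield concentration of the resolvent at that scale. The bootstrap in the spectral parameter and the notation $\prec$ come from random matrix theory \cite{EYb}. No expansion in Feynman graphs is used.

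Section~\ref{sec:kin} completes the proofs. In Section~\ref{sec:appl} we turn to \eqref{eq:wave} and to Maxwell's equations, and show that the scattering rate is positive for Poisson distributed inclusions of any contrast.

\section{Symmetric hyperbolic systems with random coefficients}\label{sec:set}

Throughout, $d\geq2$, $H=L^2(\R^d)^N$, $D=-i\nabla$, $\hat\xi=\xi/|\xi|$, $\jb x=(1+|x|^2)^{1/2}$, and
\[
 h\coloneqq\eps^d,\qquad\lambda\coloneqq\eps^{d/2}.
\]
Scalar products are linear in the second argument. We identify a translation invariant operator with its symbol. The space $\PW_a$ consists of those $f\in H$ whose Fourier transform is supported in $\{|\xi|\leq a\}$.

Let $L=L(D)=\sum_lL_lD_l\neq0$ with constant Hermitian matrices $L_l$. We consider
\begin{equation}\label{eq:sys}
 iM_\eps\partial_tU=LU,\qquad M_\eps=M(\cdot/\eps),
\end{equation}
under the following assumptions.
\begin{enumerate}
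\item[(A1)] $M$ is a measurable random field of Hermitian matrices with $0<\alpha\leq M\leq\beta$. Its law is invariant under translations of $\R^d$.
\item[(A2)] There are $\ell>0$ and independent random elements $Z_v$, indexed by the points of a lattice in $\R^d$, such that for every ball $B$ the field $M|_B$ is a measurable function of those $Z_v$ with $\operatorname{dist}(v,B)\leq\ell$.
\end{enumerate}
Local functions of a Poisson process or of white noise satisfy (A2). The homogenised matrix is $M_{\hom}=\E[M\Phi]$. Here $\Phi$ is the stationary square integrable matrix field with $\E\Phi=1$, $L\Phi=0$, and $\E[\Psi^*M\Phi]=0$ for all centred stationary square integrable $\Psi$ with $L\Psi=0$.
\begin{enumerate}
\item[(A3)] $M_{\hom}=1$, and the eigenvalues of $L(\xi)$ belong to $\{0,\pm|\xi|\}$.
\end{enumerate}
Let $\Pi(\xi)=\frac12(L(\hat\xi)^2+L(\hat\xi))$ be the eigenprojection for $|\xi|$.
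\begin{enumerate}
\item[(A4)] There is a subgroup of $O(d)$ with a unitary representation $\pi$ on $\mathbb C^N$ such that $L(g\xi)=\pi(g)L(\xi)\pi(g)^*$, the field $\pi(g)M(g^{-1}\cdot)\pi(g)^*$ has the law of $M$, and the stabiliser of each $\xi\neq0$ acts irreducibly on $\rge\Pi(\xi)$.
\end{enumerate}
If $\Pi$ has rank one, then (A4) holds with the trivial group. For \eqref{eq:wave}, (A3) is only a choice of coordinates, see Section~\ref{sec:appl}.

In Theorem~\ref{thm:weak} we shall attach to $M$ a centred Gaussian Hermitian matrix $X$. Its covariance
\[
 Q(Y)\coloneqq\E[XYX]\qquad(Y\in\mathbb C^{N\times N})
\]
is given by a static corrector problem, see \eqref{eq:Q}.

\begin{definition}
The \emph{collision operator} $\cK$ and the \emph{scattering rate} $\sigma$ are defined by
\[
 (\cK\phi)(\xi)=\frac{|\xi|^2}{(2\pi)^{d-1}}\int_{|\xi'|=|\xi|}\Pi(\xi)\,Q\big((\Pi\phi\Pi)(\xi')\big)\,\Pi(\xi)\,dS(\xi'),\qquad \cK1=\sigma\Pi.
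\]
\end{definition}

By (A4) and Schur's lemma, $\sigma$ is a well-defined scalar. It is nonnegative and homogeneous of degree $d+1$. The operator $\cK$ is symmetric for the pairing $\int\tr(\phi\psi)\,d\xi$, so it acts on measures by duality. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Kbd}
 |\cK\phi(\xi)|\leq\sigma(\xi)\sup_{|\xi'|=|\xi|}|\phi(\xi')|.
\end{equation}

The operator $\cA_\eps=M_\eps^{-1}L$ is self-adjoint for the energy norm $\|U\|_\eps^2=\jb{U,M_\eps U}$. Fix $j\in C_c^\infty(0,\infty)$ and $a>0$. For deterministic $f\in\PW_a$ we study the solution
\[
 U_\eps(t)=e^{-it\cA_\eps}J_\eps f,\qquad J_\eps\coloneqq j(\cA_\eps)M_\eps^{-1},
\]
of \eqref{eq:sys}. By Duhamel's formula, this is the wave left behind by a source $s(t)f(x)$ whose pulse $s$ has spectrum $j(\omega)=\int e^{i\omega t}s(t)\,dt$. The homogenised counterpart of $J_\eps$ is $J\coloneqq j(|D|)\Pi(D)$.

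\begin{theorem}[Rayleigh's law]\label{thm:A}
Assume \textnormal{(A1)--(A4)}. There are real functions $\Omega_\eps$ with $\Omega_\eps-|\cdot|\to0$ in $W^{1,\infty}(\R^d)$ such that the following holds for
\[
 S_\eps(t)\coloneqq\exp\big(-it\Omega_\eps(D)-\tfrac12ht\sigma(D)\big).
\]
For every $t_0>0$, uniformly in $0\leq t\leq t_0/h$ and in $f,g$ from the unit ball of $\PW_a$,
\begin{enumerate}
\item[(a)] $\|\E U_\eps(t)-JS_\eps(t)f\|\to0$ as $\eps\to0$;
\item[(b)] $\E\|U_\eps(t)-J_\eps g\|_\eps^2=\|J(g-S_\eps(t)f)\|^2+\|(1-e^{-ht\sigma(D)})^{1/2}Jf\|^2+o(1)$.
\end{enumerate}
\end{theorem}

Part (b) identifies the lifespan of homogenisation at once.

\begin{corollary}
Let $f\in\PW_a$. If $t_\eps=o(\eps^{-d})$, then
\[
 \sup_{0\leq t\leq t_\eps}\E\|U_\eps(t)-J_\eps e^{-it\Omega_\eps(D)}f\|_\eps^2\to0.
\]
If $\sigma(D)Jf\neq0$ and $t>0$, then $\liminf_{\eps\to0}\E\|U_\eps(t\eps^{-d})-J_\eps g_\eps\|^2_\eps>0$ for every bounded deterministic family $(g_\eps)_\eps$ in $\PW_a$.
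\end{corollary}

\begin{theorem}[Radiative transfer]\label{thm:B}
Assume \textnormal{(A1)--(A4)}. Let $(f_\eps)_\eps$ be deterministic and bounded in $\PW_a$. Assume that there is a finite matrix-valued measure $W^{\mathrm{in}}$ on $\R^d\times\R^d$ with
\[
 \jb{f_\eps,e^{ihk\cdot x}\phi(D)f_\eps}\to\int e^{ik\cdot x}\tr\big(\phi(\xi)\,dW^{\mathrm{in}}(x,\xi)\big)
\]
for all $k\in\R^d$ and $\phi\in C_c^\infty(\R^d)^{N\times N}$. Let $U_\eps(t)=e^{-it\cA_\eps}J_\eps f_\eps$. Then, for all such $k$ and $\phi$ and locally uniformly in $t\geq0$,
\[
 \E\jb{U_\eps(t/h),e^{ihk\cdot x}\phi(D)U_\eps(t/h)}\to\int e^{ik\cdot x}\tr(\phi\,dW_t),
\]
where $W$ is the solution of
\begin{equation}\label{eq:rte}
 \partial_tW+\hat\xi\cdot\nabla_xW=\cK W-\sigma W,\qquad W_0=|j(|\xi|)|^2\,\Pi W^{\mathrm{in}}\Pi.
\end{equation}
\end{theorem}

The hypothesis holds, for instance, for a fixed $f_\eps=f$, and for wave packets $h^{d/2}f(hx)e^{i\xi_0\cdot x}$ with band-limited $f$. Equation \eqref{eq:rte} is a bounded perturbation of free transport on $\{|\xi|\in\spt j\}$ and hence well-posed.

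We close this section with the probabilistic notation. For a deterministic $\Lambda>0$ we write $Y\prec\Lambda$, or $Y=O_\prec(\Lambda)$, if
\[
 (\E|Y|^p)^{1/p}\leq C_{p,\delta}\,\eps^{-\delta}\Lambda\qquad(p<\infty,\ \delta>0)
\]
for small $\eps$, uniformly in all space and frequency variables. The notation is also used for deterministic $Y$. Let $\Lambda$ lie between two powers of $\eps$. We shall use two elementary rules.
\begin{enumerate}
\item[(R1)] If $Y(x)\prec\Lambda$ and $|Y(x)|\leq C_n\jb x^{-n}$ for all $n$, then $Y(x)\prec\Lambda\jb x^{-n}$ for all $n$. To see this, write $|Y|=|Y|^{1-\delta}|Y|^\delta$.
\item[(R2)] If $Y(x)\prec\Lambda$, then $|Y(x)|\leq\eps^{-\delta}\Lambda+Y'(x)$ with $Y'(x)\prec\eps^n$ for all $n$, by Markov's inequality. Hence $\int|Y|\mu\leq\eps^{-\delta}\Lambda\int\mu+O_\prec(\eps^n)$, simultaneously for all random weights $0\leq\mu\leq\bar\mu$, where $\bar\mu$ is deterministic and $\int\bar\mu\leq\eps^{-C}$. The same holds for sums.
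\end{enumerate}

Given a \emph{block size} $s\geq\eps$, we group the $Z_v$ according to the cube $s(w+[0,1)^d)$, $w\in\Z^d$, that contains $\eps v$. Unless stated otherwise, $s=1$. Let $Y^w$ be the result of replacing the $w$th group in $Y$ by an independent copy. This changes $M_\eps$ only in the ball $B_w=B(sw,Cs)$. The Efron--Stein inequality in the form of \cite[Theorem 2]{BBLM} gives
\begin{equation}\label{eq:ES}
 \E|Y-\E Y|^p\leq C_p\,\E\Big(\sum_w|Y-Y^w|^2\Big)^{p/2}\qquad(2\leq p<\infty).
\end{equation}
Enumerate $\Z^d$, and let $Y_{[w]}$ be the conditional expectation of $Y-Y^w$ given the groups up to $w$. These are the martingale differences of $Y$. Therefore, for square integrable $Y$ and $F$,
\begin{equation}\label{eq:cov}
 \E[(Y-\E Y)F]=\sum_w\E[Y_{[w]}(F-F^w)].
\end{equation}

\section{Block matrix representation and a nonlocal material law}\label{sec:law}

Put $b=1-M_\eps/\beta$, so that $0\leq b\leq\theta\coloneqq1-\alpha/\beta<1$. Fix a radial $\chi\in C_c^\infty(B(0,2))$ with $0\leq\chi\leq1$ and $\chi=1$ on $B(0,1)$. For $r>0$ let $\chi_r=\chi(rD)$ and $\rho_r=\chi(rD/2)$. Thus $\rho_r\chi_r=\chi_r$. Let $\Gamma(z)$ have the symbol
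\[
 1-L(\hat\xi)^2+\frac{\beta z}{\beta z-|\xi|}\Pi(\xi)+\frac{\beta z}{\beta z+|\xi|}\Pi(-\xi).
\]
Then $\Gamma(z)=\beta z(\beta z-L)^{-1}$ for $z\notin\R$, and $\Gamma(0)$ is the orthogonal projection onto $\ker L$. For $|z|\leq z_r\coloneqq1/(2\beta r)$ the operator
\[
 \Gamma_r=\Gamma_r(z)\coloneqq(1-\chi_r^2)\Gamma(z)
\]
has norm at most $1$. Its symbol vanishes for $|\xi|\leq1/r$, and its derivatives of order $n$ are bounded by $C_n|\xi|^{-n}$.

\begin{definition}
For $|z|\leq z_r$ let $T_r\coloneqq b(1-\Gamma_rb)^{-1}$. The \emph{nonlocal material law at scale $r$} is
\[
 \cM(z)\coloneqq\beta(1-\chi_rT_r\chi_r).
\]
We write $\cM=m+V$, where $m=\E\cM$ is a Fourier multiplier.
\end{definition}

\begin{remark}
Write $M_\eps/\beta=(a_{il})_{i,l\in\{0,1\}}$ according to $H=\ker L\oplus\overline{\rge}\,L$. A direct computation gives
\[
 b(1-\Gamma(0)b)^{-1}=\begin{pmatrix}a_{00}^{-1}-1&-a_{00}^{-1}a_{01}\\-a_{10}a_{00}^{-1}&1-(a_{11}-a_{10}a_{00}^{-1}a_{01})\end{pmatrix}.
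\]
These are the four expressions that characterise nonlocal $H$-convergence in \cite{W}. The operator $T_r$ is their high frequency version.
\end{remark}

\begin{proposition}\label{prop:red}
\begin{enumerate}
\item[(a)] $\cM$ is holomorphic, $\|\cM(z)\|\leq\beta/(1-\theta)$, and $\cM(z)^*=\cM(\bar z)$. For real $z$ we have $\alpha\leq\cM(z)\leq\beta$.
\item[(b)] Let $z\notin\R$, $f\in\PW_{1/r}$ and $U=(L-zM_\eps)^{-1}f$. Then $(L-z\cM(z))\chi_rU=f$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The first three claims follow from the Neumann series. Let $z$ be real and $Y=\chi_rb^{1/2}$. Since $\Gamma_r\leq1-\chi_r^2$, we have $1-b^{1/2}\Gamma_rb^{1/2}\geq1-\theta+Y^*Y$. As $\|Y\|^2\leq\theta$, this gives
\[
 0\leq\chi_rT_r\chi_r=Y(1-b^{1/2}\Gamma_rb^{1/2})^{-1}Y^*\leq Y(1-\theta+Y^*Y)^{-1}Y^*\leq\theta.
\]
(b) The equation for $U$ reads $(L-\beta z)U+\beta zbU=f$. Applying $(1-\chi_r^2)(L-\beta z)^{-1}$ yields $(1-\chi_r^2)U=\Gamma_rbU$. Hence $bU=T_r\chi_r^2U$. Insert this into the equation and apply $\chi_r$.
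\end{proof}

From now on $r$ is fixed, $\rho=\rho_r$, and constants may depend on $r$ unless we say otherwise.

\begin{definition}
A family $(Y_w)_{w\in\Z^d}$ of random operators is \emph{local of size $\Lambda$} if $Y_w=\rho Y_w\rho$ and the kernels satisfy $Y_w(x,y)\prec\Lambda\jb{x-w}^{-n}\jb{y-w}^{-n}$ for all $n$.
\end{definition}

We describe the covariance of $V$ by the linear maps
\[
 q(\xi_1,\xi_2,\xi_3)Y\coloneqq\frac1h\int\E[V(0,x_1)\,Y\,V(x_2,x_3)]\,e^{i\sum_l\xi_l\cdot x_l}\,dx_1dx_2dx_3 .
\]

\begin{theorem}\label{thm:weak}
There are $c>0$ and a centred Gaussian Hermitian matrix $X$, independent of $r$, such that the following holds uniformly in $|z|\leq z_r$.
\begin{enumerate}
\item[(a)] The family $(V-V^w)_w$ is local of size $\lambda$.
\item[(b)] $\E[V(x_0,x_1)\otimes V(x_2,x_3)]\prec h\jb{\max|x_i-x_l|}^{-n}$ for all $n$. In particular, $q$ and each of its derivatives in $(\xi_1,\xi_2,\xi_3)$ is $\prec1$.
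\item[(c)] $m(\xi)=1+O(\eps^c)$ for $|\xi|\leq1/r$, and $q=Q+O(\eps^c)$ for $|\xi_1|,|\xi_2|,|\xi_3|\leq1/(4r)$.
\end{enumerate}
\end{theorem}

The proof uses two lemmas, the first of which is deterministic.

\begin{lemma}\label{lem:det}
The iterated commutators of $\cM$ with the coordinate functions are bounded, uniformly in $\eps$, $z$ and the realisation. Moreover, for all $n$,
\[
 |(\rho T_r\rho)(x,y)|\leq C_n\jb{x-y}^{-n},\qquad|(\rho(T_r-T_r^w)\rho)(x,y)|\leq C_n\jb{x-w}^{-n}\jb{y-w}^{-n}.
\]
\end{lemma}
\begin{proof}
Conjugation with $e^{i\zeta\cdot x}$ fixes $b$ and translates the symbols of $\Gamma_r$ and $\chi_r$. Differentiating in $\zeta$, we find that $(1-\Gamma_rb)^{-1}$, $(1-b\Gamma_r)^{-1}$, $T_r$ and $\cM$ have bounded iterated commutators with the coordinates. By Leibniz' rule, these operators and their adjoints are bounded on $L^2$ with weight $\jb{\cdot-y}^n$, uniformly in $y$. The kernel of $\rho$ is a Schwartz function, so the first estimate follows. The second follows from
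\begin{equation}\label{eq:TT}
 T_r-T_r^w=(1-b\Gamma_r)^{-1}(b-b^w)(1-\Gamma_rb^w)^{-1},
\end{equation}
as $b-b^w$ is supported in $B_w$.
\end{proof}

The next lemma compares two scales. We put $v_s\coloneqq\rho_s(T_s-\E T_s)\rho_s$.

\begin{lemma}\label{lem:two}
Let $0<s\leq1/2$ and $|z|\leq z_1$. There are uniformly bounded deterministic Fourier multipliers $T^0,F_1,F_2$ such that, for all $f,g\in\PW_4$,
\[
 \big|\jb{f,(T_1-T^0)g}-\jb{F_1f,v_sF_2g}\big|\leq C\|v_s^*F_1f\|\,\|v_sF_2g\|.
\]
On $\PW_1$ we have $F_1=F_2=1$ and $T^0=\E T_s$.
\end{lemma}
\begin{proof}
Let $\Upsilon=\Gamma_1-\Gamma_s$, $\bar T=\E T_s$ and $\tilde T=T_s-\bar T$. From $1-\Gamma_1b=(1-\Upsilon T_s)(1-\Gamma_sb)$ we obtain $T_1=T_s(1-\Upsilon T_s)^{-1}$.

We show that $1-\Upsilon\bar T$ is invertible as well. For $g\in H$ the function $u\mapsto\|u\|^2-\theta^2\|g+\Gamma_su\|^2$ is convex. It is nonpositive at $u=T_sg$, because $T_sg=b(g+\Gamma_sT_sg)$. By Jensen's inequality, $\|\bar Tg\|\leq\theta\|g'\|$ for $g'=g+\Gamma_s\bar Tg$. Thus
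\[
 \|(1-\Upsilon\bar T)g\|=\|g'-\Gamma_1\bar Tg\|\geq(1-\theta)\|g'\|\geq\tfrac{1-\theta}{1+\theta}\|g\|.
\]
A multiplier with values in square matrices that is bounded below is invertible.

Put $F_2=(1-\Upsilon\bar T)^{-1}$, $T^0=\bar TF_2$ and $F_1^*=(1-\bar T\Upsilon)^{-1}=1+T^0\Upsilon$. The resolvent identity gives
\[
 T_1-T^0=(1+T_1\Upsilon)\tilde TF_2=F_1^*\tilde T(1+\Upsilon T_1).
\]
Inserting the second expression into the first, we get
\[
 T_1-T^0=F_1^*\big(\tilde T+\tilde T(\Upsilon+\Upsilon T_1\Upsilon)\tilde T\big)F_2.
\]
It remains to note that $\Upsilon=\rho_s\Upsilon\rho_s$, that $\rho_s=1$ on $\PW_4$, and that $\Upsilon=0$ on $\PW_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
A dilation transforms the parameters $(\eps,r,z)$ into $(\eps/r,1,rz)$. For (a) it therefore suffices, by Lemma~\ref{lem:det} and (R1), to prove
\begin{equation}\label{eq:gam}
 v_1(x,y)\prec\eps^\gamma\quad\text{uniformly in }|z|\leq z_1
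\end{equation}
for $\gamma=d/2$. An entry of $v_1(x,y)$ equals $Y-\E Y$, where $Y=\jb{f,T_1g}$ and $f,g\in\PW_4$ are translates of fixed Schwartz functions.

We first obtain \eqref{eq:gam} for some $\gamma>0$. By the theorems of Mikhlin and Riesz--Thorin, there is $p>2$ with $\theta\|\Gamma_1\|_{L^p\to L^p}\leq(1+\theta)/2$. So $(1-\Gamma_1b)^{-1}$ is uniformly bounded on $L^p$. With block size $\eps$, formula \eqref{eq:TT} and H\"older's inequality give
\[
 |Y-Y^w|\leq C\eps^{d(1/2-1/p)}\|(1-\Gamma_1^*b)^{-1}f\|_{L^2(B_w)}.
\]
The balls $B_w$ have bounded overlap. Thus \eqref{eq:ES} yields \eqref{eq:gam} with $\gamma=d(1/2-1/p)$.

Next, assume \eqref{eq:gam} for some $\gamma>0$ and let $\eps^{1/4}\leq s\leq2\eps^{1/4}$. Take the block size $s$. By dilation, Lemma~\ref{lem:det} and (R1),
\begin{align*}
 v_s(x,y)&\prec s^{-d}(\eps/s)^\gamma\jb{(x-y)/s}^{-n},\\
 (v_s-v_s^w)(x,y)&\prec s^{-d}(\eps/s)^\gamma\jb{x/s-w}^{-n}\jb{y/s-w}^{-n}.
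\end{align*}
Let $f,g\in\PW_4$ be deterministic. The first bound and the inequalities of Minkowski and Young show that $\|v_sg\|+\|v_s^*g\|\prec(\eps/s)^\gamma\|g\|$. The second bound and \eqref{eq:ES} show that
\[
 \jb{f,v_sg}\prec s^{d/2}(\eps/s)^\gamma\|f\|\|g\|_\infty,
\]
and $\|g\|_\infty\leq C\|g\|$. By Lemma~\ref{lem:two}, estimate \eqref{eq:gam} holds with $\gamma$ replaced by $\min\{\frac32\gamma,\frac34\gamma+\frac d8\}$. The iterates of this map converge to $d/2$. In view of the definition of $\prec$, this proves (a). Part (b) follows from (a) and \eqref{eq:cov}.

For (c) we may assume $r=1$. Let $s$ be as before, and let $m_s,V_s,q_s$ belong to the scale $s$. With $\gamma=d/2$, Lemma~\ref{lem:two} gives
\begin{equation}\label{eq:close}
 \jb{f,(T_1-T_s)g}\prec(\eps/s)^d\|f\|\|g\|\leq\lambda^{3/2}\|f\|\|g\|\qquad(f,g\in\PW_1).
\end{equation}
Denote by $m^\circ(\eps)$ and $q^\circ(\eps)$ the values of $m$ and $q$ at the origin for the parameters $(\eps,1,0)$. By dilation, Lemma~\ref{lem:det}, part (b) and Cauchy's estimate in $z$, we have $m_s=m^\circ(\eps/s)+O(s)$ and $q_s=q^\circ(\eps/s)+O_\prec(s)$ at bounded frequencies. Taking expectations in \eqref{eq:close}, we obtain
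\begin{equation}\label{eq:mclose}
 m(\xi)=m^\circ(\eps/s)+O(\eps^c)\qquad(|\xi|\leq1).
\end{equation}
For scalar functions $f_l(x)=\int e^{ix\cdot\xi}\hat f_l(\xi)\,d\xi$ write $V[f_0,f_1]=\iint f_0(x)V(x,y)f_1(y)\,dx\,dy$. By stationarity,
\begin{equation}\label{eq:test}
 \E\big[V[f_0,f_1]\,Y\,V[f_2,f_3]\big]=(2\pi)^dh\int q(\xi_1,\xi_2,\xi_3)Y\,\hat f_0(-\xi_1-\xi_2-\xi_3)\prod_{l=1}^3\hat f_l(\xi_l)\,d\xi_l .
\end{equation}
Suppose that the $\hat f_l$ are supported in the unit ball. Since $V[f_0,f_1]\prec\lambda\|f_0\|\|f_1\|$, estimate \eqref{eq:close} shows that the left-hand side changes by $O_\prec(\lambda^{5/2}\prod\|f_l\|)$ when $V$ is replaced by $V_s$. Given $|\xi_l|\leq1/4$, let $\hat f_l$ be the indicator function of $B(\xi_l,\delta)$ for $l=1,2,3$, and $\hat f_0$ that of $B(-\xi_1-\xi_2-\xi_3,3\delta)$. As $\nabla q\prec1$, we get
\[
 q(\xi_1,\xi_2,\xi_3)-q^\circ(\eps/s)\prec s+\delta+\lambda^{1/2}\delta^{-d}.
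\]
For $\delta=\lambda^{1/(2d+2)}$ this is $O(\eps^c)$.

The last estimate and \eqref{eq:mclose} hold for all $s$ in a dyadic interval. Hence $m^\circ$ and $q^\circ$ vary by $O(\eps^c)$ on $[\eps/2,\eps]$, and so they converge at an algebraic rate. This proves (c), up to identifying the limits.

To this end, dilate to the parameters $(1,r,0)$ with $r\to\infty$. Let $\Phi_r=(1-\Gamma_r(0)b)^{-1}1$, where multipliers act on stationary square integrable fields by the spectral theorem. Then $\E\Phi_r=1$ and $m^\circ(1/r)=\E[M\Phi_r]$. By ergodicity, $\Gamma_r(0)$ converges strongly to the orthogonal projection onto the centred stationary fields in the kernel of $L$. Thus $\Phi_r\to\Phi$ and $m^\circ\to M_{\hom}=1$. The limit of $q^\circ$ is
\begin{equation}\label{eq:Q}
 Q(Y)=\lim_{r\to\infty}\int\E[\Xi_r(0)\,Y\,\Xi_r(x)]\,dx,\qquad\Xi_r=\beta\chi_r(b\Phi_r-\E b\Phi_r).
\end{equation}
Finally, return to the parameters $(\eps,1,0)$. Take a real radial Schwartz function $f$ with frequencies in $B(0,1/4)$ and $\int f^4=1$. The matrices $X_\eps=V[f,f]/\lambda$ are centred and Hermitian, their law is invariant under conjugation with $\pi(g)$, and $\E[X_\eps YX_\eps]\to Q(Y)$ by \eqref{eq:test}. So their covariances converge. Let $X$ be Gaussian with the limiting covariance.
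\end{proof}

We record how $q$ will be used. If $B=e^{ihk\cdot x}\Psi(D)$ with bounded $\Psi$, then stationarity gives $\E[VBV]=h\,e^{ihk\cdot x}\Psi^\sharp(D)$, where
\begin{equation}\label{eq:sharp}
 \Psi^\sharp(\xi)=(2\pi)^{-d}\int_{|\xi'|\leq2/r}q(\xi'+hk,-\xi',\xi)\Psi(\xi')\,d\xi'.
\end{equation}
If the kernel of $\rho B\rho$ is $\prec1$, then Theorem~\ref{thm:weak}(b) shows that
\begin{equation}\label{eq:sharpbd}
 |\Psi^\sharp|+|\nabla\Psi^\sharp|\prec1.
\end{equation}

\section{A self-consistent equation for averaged resolvents}\label{sec:dyson}

Fix compact intervals $I,I'\subseteq(0,\infty)$ with $\spt j\subseteq\operatorname{int}I$ and $I\subseteq\operatorname{int}I'$, and put $\cN=\{\xi;|\xi|\in I'\}$. Let $r$ be so small that $\max I'+1\leq z_r/2$. Note that $z_r/2\leq1/(4r)$, since $\beta\geq1$. Fix $\tau>0$, and let
\[
 z=\omega+i\eta,\qquad\omega\in I,\quad\tau h\leq\eta\leq1.
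\]
From now on $\cM=m+V$ is evaluated at the \emph{real} frequency $\omega$. We define
\[
 G=(L-zm)^{-1},\qquad R=(L-z\cM)^{-1},\qquad K=\rho R\rho.
\]
A bar over a random operator denotes its expectation. By Proposition~\ref{prop:red}(a),
\begin{equation}\label{eq:ward}
 \|R\|\leq\frac1{\alpha\eta},\qquad\alpha\eta RR^*\leq\Im R,\qquad\alpha\eta R^*R\leq\Im R.
\end{equation}

Let $A=e^{ihk\cdot x}\phi(D)$ with fixed $k$ and $\phi\in C_c^\infty(\R^d)^{N\times N}$. In order to treat $R$ and $R^*AR$ at the same time, we put
\[
 \bH=\begin{pmatrix}L-\bar zm&-hA\\0&L-zm\end{pmatrix},\quad\bW=\begin{pmatrix}\bar zV&0\\0&zV\end{pmatrix},\quad\bR=(\bH-\bW)^{-1}=\begin{pmatrix}R^*&hR^*AR\\0&R\end{pmatrix},
\]
and $\bK=\rho\bR\rho$. We have $\|\bR\|\leq C/\eta$, and the iterated commutators of $\bH-\bW$ with the coordinates are bounded. So those of $\bR$ of order $n$ are $O(\eta^{-1-n})$, and
\begin{equation}\label{eq:CT}
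 |\bK(x,y)|\leq C_n\eta^{-1}\jb{\eta(x-y)}^{-n}.
\end{equation}
This bound supplies the majorants required in (R2).

We begin with the deterministic resolvent.

\begin{lemma}\label{lem:G}
For small $\eps$ there are a real function $\nu$ and a Hermitian matrix function $P$ on $I\times\cN$, converging to $|\xi|$ and $\Pi(\xi)$ with all derivatives, such that the following holds. Put $\fg=|\nu-z|^{-1}$ on $\cN$, and $P=0$, $\fg=1$ outside $\cN$.
\begin{enumerate}
\item[(a)] $G=P/(\nu-z)+G'$, where $G'$ and its derivatives in $(\omega,\eta)$ are bounded for $0\leq\eta\leq1$, and $\Im G'=O(\eta)$.
\item[(b)] $PmP=P$. If a matrix $Y$ commutes with the stabiliser of $\xi$, then $P(\xi)YP(\xi)$ is a multiple of $P(\xi)$.
\item[(c)] $\int_I\fg\,d\omega+\int_{|\xi|\leq4/r}\fg\,d\xi\prec1$. If $|\Psi|\leq\fg$, then the convolution kernel of $\rho\Psi(D)\rho$ has $L^6$-norm and $L^\infty$-norm $\prec1$.
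\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:det} and Cauchy's estimates, all derivatives of $m$ in $(\omega,\xi)$ are bounded. By Theorem~\ref{thm:weak}(c) and interpolation, $m\to1$ on $I\times\cN$ with all derivatives. Let $\tilde\Pi$ be the spectral projection of $m^{-1/2}L(\xi)m^{-1/2}$ for the eigenvalues near $|\xi|$. The matrix $m(\xi)$ commutes with the stabiliser of $\xi$. So $\tilde\Pi$ maps $\rge\Pi$ onto $\rge\tilde\Pi$ as an isomorphism of representations, and $\rge\tilde\Pi$ is irreducible. By Schur's lemma there is only one eigenvalue $\nu$ near $|\xi|$. With $P=m^{-1/2}\tilde\Pi m^{-1/2}$ we obtain (b), and (a) on $\cN$.

For $|\xi|\leq1/r$ outside $\cN$, the matrix $G$ is a small perturbation of the bounded matrix $(L(\xi)-z)^{-1}$. For $|\xi|\geq1/r$ we have $-\beta zG=(1-\Gamma(z)(1-m/\beta))^{-1}\Gamma(z)$ with $|\Gamma(z)|\leq1$ and $|1-m/\beta|\leq\theta$. Since $G'$ is Hermitian for $\eta=0$, (a) follows.

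The integrals in (c) are $O(\log(2/\eta))$, which also gives the $L^\infty$-bound. For $u$ near $I$, the level sets $S_u=\{\nu(\omega,\cdot)=u\}$ are $C^\infty$-close to spheres. The Stein--Tomas theorem \cite[Chapter IX]{Ste} states that $\|\widehat{\Psi\,dS}\|_{L^p}\leq C\|\Psi\|_{L^2(S_u)}$ for $p\geq2(d+1)/(d-1)$, and the constant is uniform for this family. The exponent $p=6$ is admissible. We integrate over $u$ with the coarea formula and lose a logarithm. The remaining part of $\rho\Psi\rho$ is bounded with bounded support, so its kernel is bounded in $L^2\cap L^\infty$.
\end{proof}

The main result of this section reads as follows.

\begin{theorem}\label{thm:dyson}
Let $\eta=\tau h$. Then $\bK(x,y)\prec1$, $\bar R\prec\fg$, and
\[
 \big\|(\bH-\E[\bW\bar\bR\bW])\bar\bR-1\big\|\prec\lambda^{1/7}.
\]
\end{theorem}

We prepare the proof with two lemmas.

\begin{lemma}\label{lem:res}
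Assume $\bK(x,y)\prec\Lambda_0$, where $1\leq\Lambda_0\leq1/\lambda$.
\begin{enumerate}
\item[(a)] $\bar R\prec(1+h\Lambda_0/\eta)\fg$.
\item[(b)] If $\int|\bK(x,y)|^4+|\bK(y,x)|^4\,dx\prec\Lambda_1$ with $\Lambda_1\geq1$, then $(\bK-\bar\bK)(x,y)\prec\lambda\Lambda_1^{1/2}$.
\item[(c)] If $\Lambda_0=1$ and $(\bK-\bar\bK)(x,y)\prec\Lambda$ with $\Lambda\geq\lambda$, then $\|\E[\bW\bR]-\E[\bW\bar\bR\bW]\bar\bR\|\prec h\Lambda/\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use two consequences of the inequalities of H\"older, Minkowski and Young. Let $(Y_w)$ and $(Y'_w)$ be local of sizes $\mu$ and $\mu'$. If the kernels of $\rho F_w\rho$ are $\prec\mu''$, then $(Y_wF_wY'_w)$ is local of size $\mu\mu'\mu''$. Moreover, $\|\sum_wY_w^*f\|\prec\mu\|f\|$ for deterministic $f$, and hence
\begin{equation}\label{eq:sum}
 \Big\|\E\Big[\sum_wY_w\bR\Big]\Big\|\prec\mu/\eta.
\end{equation}
By Theorem~\ref{thm:weak}(a), $\Delta_w=\bW-\bW^w$ is local of size $\lambda$. The resolvent identity reads
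\begin{equation}\label{eq:resid}
 \bR-\bR^w=\bR^w\Delta_w\bR=\bR(\Delta_w-\Delta_w\bR^w\Delta_w)\bR.
\end{equation}
Note that $\bR^w$ has the law of $\bR$.

(a) Let $Y$ be a random operator such that $(Y-Y^w)_w$ is local of size $\mu$. Then so is $(Y_{[w]})_w$. By \eqref{eq:cov}, \eqref{eq:resid} and \eqref{eq:sum},
\begin{equation}\label{eq:ibp}
 \E[(Y-\bar Y)\bR]=\E\Big[\sum_wY_{[w]}\bR^w\Delta_w\bR\Big]=O_\prec(\mu\Lambda_0\lambda/\eta)
\end{equation}
in operator norm. Take $Y=\bW$ and use $\bar R=G(1+z\E[VR])$.

(b) By \eqref{eq:resid}, $\bK-\bK^w=\bK Y_w\bK$ with $(Y_w)$ local of size $\lambda$. Let $\varpi=\jb\cdot^{-d-1}$. The Cauchy--Schwarz inequality gives
\[
 |(\bK-\bK^w)(x,y)|^2\leq c_w\,(|\bK(x,\cdot)|^2*\varpi)(w)\,(|\bK(\cdot,y)|^2*\varpi)(w),
\]
where
\[
 c_w=\iint\frac{|Y_w(x',y')|^2}{\varpi(x'-w)\varpi(y'-w)}\,dx'dy'\prec h.
\]
We have $\sum_w(F*\varpi)(w)^2\leq C\int F^2$. By (R2) and the Cauchy--Schwarz inequality, the sum over $w$ is therefore $\prec h\Lambda_1$. Now apply \eqref{eq:ES}.

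(c) In \eqref{eq:ibp} with $Y=\bW$ we replace $\bR^w$ by $\bar\bR$. By \eqref{eq:sum} the error is $\prec h\Lambda/\eta$. Integrating out the independent copies, we are left with $\E[Y\bR]$ for
\[
 Y=\sum_w\bW_{[w]}\bar\bR\,(\bW-\E_w\bW),
\]
where $\E_w$ integrates over the $w$th group. By \eqref{eq:cov}, $\bar Y=\E[\bW\bar\bR\bW]$.

We claim that $(Y-Y^v)_v$ is local of size $h$. Let $F$ be $\bW_{[w]}$ or $\bW-\E_w\bW$. The kernel of $F-F^v$ obeys the bounds of a local family of size $\lambda$ centred at $w$. It also obeys those centred at $v$. Indeed, the moments of $F-F^v$ and $F-\E_vF$ are comparable, and $\E_v$ commutes with the conditional expectations defining $F$. The geometric mean of the two bounds is a bound centred at $w$ with an extra factor $\jb{v-w}^{-n}$. Summation over $w$ proves the claim.

Hence \eqref{eq:ibp} applies to $Y$ and gives $\|\E[Y\bR]-\bar Y\bar\bR\|\prec h\lambda/\eta$.
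\end{proof}

\begin{lemma}\label{lem:boot}
Let $0<\kappa<1$ and $\eta=\lambda^{2-\kappa}$. Then
\begin{equation}\label{eq:loc}
 \|\bar K\|_{L^6}+\|\bar K\|_{L^\infty}\prec1,\qquad(K-\bar K)(x,y)\prec\lambda^{1/2},
\end{equation}
and $\int|K(x,y)|^4+|K(y,x)|^4\,dx\prec\lambda^{-1}$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{lem:res} with $A=0$. Let $\lambda^{2-\kappa}\leq\eta\leq1$, and assume for the moment that $K(x,y)\prec\Lambda_0\coloneqq\lambda^{-\kappa/2}$. Then $h\Lambda_0/\eta\leq\lambda^{\kappa/2}$. So Lemmas~\ref{lem:res}(a) and \ref{lem:G}(c) give the bound for $\bar K$. By \eqref{eq:ward}, $\int|K(x,y)|^2dx\leq C|K(y,y)|/\eta\prec\Lambda_0/\eta$.

Suppose that $(K-\bar K)(x,y)\prec\Lambda$. Pointwise we have
\[
 |K|^4\leq8|K||\bar K|^3+4|K|^2|K-\bar K|^2.
\]
The Cauchy--Schwarz inequality and (R2) therefore yield
\begin{equation}\label{eq:L4}
 \int|K(x,y)|^4dx\prec(\Lambda_0/\eta)^{1/2}+\Lambda^2\Lambda_0/\eta\leq\lambda^{-2}(\lambda+\lambda^{\kappa/2}\Lambda^2),
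\end{equation}
and likewise for $K^*$. By Lemma~\ref{lem:res}(b), we may replace $\Lambda^2$ by $\lambda+\lambda^{\kappa/2}\Lambda^2$. Starting from $\Lambda=\Lambda_0$, we reach $\Lambda=\lambda^{1/2}$ in finitely many steps. With \eqref{eq:L4}, this proves all assertions for this $\eta$. In particular, $K(x,y)\prec1$.

It remains to remove the assumption. It holds for $\eta=1$. Let $\eta\leq\eta_0$, and mark the objects belonging to $\eta_0$ with the index $0$. The resolvent identity gives
\begin{equation}\label{eq:step}
 R=YR_0=R_0+\eta_0R_0Y'R_0,\qquad\|Y\|+\|Y'\|\leq C\eta_0/\eta,
\end{equation}
with $Y=1+(z-z_0)R\cM$ and $\eta_0Y'=(z-z_0)\cM Y$. By \eqref{eq:ward}, $K_0(x,y)\prec1$ implies $K(x,y)\prec\eta_0/\eta$. So we can decrease $\eta$ by a factor $\lambda^{\kappa/2}$ at a time, and we arrive at $\lambda^{2-\kappa}$ after finitely many steps.
\end{proof}

At $\eta=\tau h$ the iteration in \eqref{eq:L4} no longer contracts. Instead, we shall use that a function in the range of $R_0$ can be large only on a small set.

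\begin{proof}[Proof of Theorem~\ref{thm:dyson}]
Let $0<\kappa<1/10$ and $\eta_0=\lambda^{2-\kappa}$. Write $R_0^\#$ for either of $R_0$ and $R_0^*$. By \eqref{eq:step}, each block of $\bR$ and of $\bR^*$ is a sum of terms $R_0^\#$ and $\eta_0R_0^\#YR_0^\#$ with $\|Y\|\leq C\lambda^{-2\kappa}$. Hence \eqref{eq:ward} and \eqref{eq:loc} give $\bK(x,y)\prec\lambda^{-2\kappa}$. They also show that the columns of $\bK(\cdot,y)$ and $\bK^*(\cdot,y)$ are built from columns of $K_0^\#(\cdot,y)$ and from functions
\[
 u=\eta_0^{1/2}\rho R_0^\#g\quad\text{with random }g,\quad\|g\|\prec\lambda^{-2\kappa}.
\]

We estimate such a function for $\|g\|\leq1$ on the ball $B=B(y,\eta^{-2})$. By \eqref{eq:ward}, for all measurable $S\subseteq B$,
\[
 |u(x)|^2\leq C|K_0(x,x)|,\qquad\|u\|^2\leq C\lambda^{-2},\qquad\|1_Su\|^2\leq C\|1_SK_01_S\|.
\]
We bound $1_S\bar K_01_S$ by Schur's test and H\"older's inequality, and $1_S(K_0-\bar K_0)1_S$ by its Hilbert--Schmidt norm. By \eqref{eq:loc} and (R2), outside an event of probability $O(\eps^n)$ for every $n$, we have
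\[
 \|1_SK_01_S\|\leq\lambda^{-\kappa}\big(|S|^{5/6}+\lambda^{1/2}|S|\big)+1,\qquad\int_S|K_0(x,x)|^2dx\leq\lambda^{-\kappa}|S|+1
\]
for all $S\subseteq B$ simultaneously. Take $S=\{x\in B;|u(x)|>\lambda^{1/7}\}$. Then $\lambda^{2/7}|S|\leq\|1_Su\|^2$. The term $\lambda^{1/2-\kappa}|S|$ can be absorbed, and so $|S|\leq C\lambda^{-12/7-6\kappa}$. Consequently,
\[
 \int_B|u|^4\leq\int_S|u|^4+\lambda^{2/7}\|u\|^2\leq C\lambda^{-12/7-7\kappa}.
\]

The complement of $B$ and the exceptional event are negligible by \eqref{eq:CT}. The columns of $K_0^\#$ are covered by Lemma~\ref{lem:boot}. Since $\kappa$ is arbitrary, we have shown
\[
 \bK(x,y)\prec1,\qquad\int|\bK(x,y)|^4+|\bK(y,x)|^4\,dx\prec\lambda^{-12/7}.
\]
Lemma~\ref{lem:res}(a) gives $\bar R\prec\fg$, and Lemma~\ref{lem:res}(b) gives $(\bK-\bar\bK)(x,y)\prec\lambda^{1/7}$. As $\bH\bar\bR=1+\E[\bW\bR]$, Lemma~\ref{lem:res}(c) concludes the proof.
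\end{proof}

\section{The kinetic limit}\label{sec:kin}

We keep the notation of Section~\ref{sec:dyson} and let $\eta=\tau h$. First, we solve the diagonal part of the self-consistent equation.

\begin{proposition}\label{prop:lor}
There is a function $\varsigma\colon I\times\cN\to\mathbb C$, independent of $\tau$, with $|\varsigma|+|\nabla_{\omega,\xi}\varsigma|\prec h$ and $\Im\varsigma=\frac h2(\sigma(\omega\hat\xi)+o(1))$ uniformly, such that
\begin{equation}\label{eq:lor}
 \bar R=\frac P{\nu-z-\varsigma}+G'+O_\prec(\lambda^{1/7}\fg).
\end{equation}
\end{proposition}
\begin{proof}
Let $\Sigma=z^2\E[V\bar RV]$. By \eqref{eq:sharpbd}, $|\Sigma|+|\nabla_\xi\Sigma|\prec h$. Theorem~\ref{thm:dyson} gives
\begin{equation}\label{eq:diag}
 (L-zm-\Sigma)\bar R=1+O_\prec(\lambda^{1/7}).
\end{equation}
We multiply by $G$ and use $\bar R\prec\fg$. For $Y=\bar R-G'$ this yields
\[
 Y=\frac P{\nu-z}(1+\Sigma Y)+O_\prec(\lambda^{1/7}\fg).
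\]
Outside $\cN$ this is the claim. On $\cN$ it implies $Y=PmY+O_\prec(\lambda^{1/7}\fg)$. By (A4) and Lemma~\ref{lem:G}(b), $P\Sigma P=sP$ with a scalar $s$, and $|s|+|\nabla_\xi s|\prec h$. As $h\fg\leq C$, we obtain
\[
 (\nu-z-s)Y=P+O_\prec(\lambda^{1/7}).
\]
From $\Im\bar R\geq0$ and $z^2=\omega^2+O(\eta)$ we get $\Im s\geq-\eta/2$ for small $\eps$. Hence $|\nu-z-s|^{-1}\prec\fg$, and \eqref{eq:lor} holds with $s$ in place of $\varsigma$.

Next, we insert this formula into \eqref{eq:sharp}. We claim that
\begin{equation}\label{eq:born}
 \Sigma=z^2\E[VGV]+O_\prec(h\lambda^{1/7}).
\end{equation}
The error term in \eqref{eq:lor} is admissible by Lemma~\ref{lem:G}(c). On each ray in $\cN$ we use $u=\nu-\omega$ as the variable. It then remains to bound integrals
\[
 \int F(u)\Big(\frac1{u-i\eta-s(u)}-\frac1{u-i\eta}\Big)du,\qquad|F|+|F'|\prec1,
\]
over intervals whose endpoints stay away from $0$. Replacing $F$ and $s$ by their values at $0$ costs $O_\prec(h\int|u|(u^2+\eta^2)^{-1}du)=O_\prec(h)$. Extending the integral to $\R$ costs $O_\prec(h)$. The resulting integral vanishes, as both poles lie in the upper half-plane. This proves \eqref{eq:born}.

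In the same variables, the singular part of $h^{-1}\E[VGV](\xi)$ consists of integrals $\int F(u)(u-i\eta)^{-1}du$. All derivatives of $F$ in $(u,\omega,\xi)$ are $\prec1$, by Theorem~\ref{thm:weak}(b) and Cauchy's estimates. Subtracting $F(0)$, we see that
\[
 \Sigma_0\coloneqq\lim_{\eta\downarrow0}\omega^2\E[VGV]
\]
exists, that $|\Sigma_0|+|\nabla_{\omega,\xi}\Sigma_0|\prec h$, and that $z^2\E[VGV]-\Sigma_0\prec h\eta$. Define $\varsigma$ by $P\Sigma_0P=\varsigma P$. Then $s-\varsigma\prec h\lambda^{1/7}$, which gives \eqref{eq:lor}.

Finally, $\Im\E[VGV]=\E[V(\Im G)V]$, and $\Im G\to\pi P\,\delta(\nu-\omega)$ as $\eta\downarrow0$. By \eqref{eq:sharp} and Theorem~\ref{thm:weak}(c),
\[
 \Im\Sigma_0=\frac{\pi h\omega^2}{(2\pi)^d}\int_{|\xi'|=\omega}Q(\Pi(\xi'))\,dS(\xi')+o(h)\quad\text{on }\cN.
\]
This is the formula for $\Im\varsigma$.
\end{proof}

Put $\Theta=\nu-\omega-\Re\varsigma$. Then
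\begin{equation}\label{eq:Theta}
 \Theta\to|\xi|-\omega\ \text{ in }C^1(I\times\cN),\qquad\nu-z-\varsigma=\Theta-ih\big(\tau+\tfrac12\sigma(\omega\hat\xi)+o(1)\big).
\end{equation}

The following lemma leads back to the original resolvent $R_\eps=(L-zM_\eps)^{-1}=(\cA_\eps-z)^{-1}M_\eps^{-1}$.

\begin{lemma}\label{lem:back}
Let $f,g$ belong to the unit ball of $\PW_{1/r}$. With $C$ independent of $r$, $\eps$ and $\eta$,
\[
 \eta\int_\R\|R_\eps f\|^2d\omega\leq C,\quad\eta\int_I\|\chi_rR_\eps f-Rf\|^2d\omega\leq Cr^2,\quad\int_I|\jb{g,(R_\eps-R)f}|\,d\omega\leq Cr.
\]
\end{lemma}
\begin{proof}
The first bound follows from the spectral theorem. By Proposition~\ref{prop:red}(b),
\[
 \chi_rR_\eps f-Rf=zR\,(\cM(z)-\cM(\omega))\,\chi_rR_\eps f.
\]
Cauchy's estimate on the disc of radius $z_r$ gives $\|\cM(z)-\cM(\omega)\|\leq Cr\eta$. With \eqref{eq:ward}, this proves the second bound. The same argument at $\bar z$ shows that $\eta\int_I\|R^*g\|^2d\omega\leq C$. The third bound follows, as its integrand is at most $Cr\eta\|R^*g\|\|R_\eps f\|$.
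\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\tau=1$ and $1/r\geq a$. For $|\xi|$ near $\spt j$, let $\Omega(\xi)$ be the unique zero of $\Theta(\cdot,\xi)$. We extend $\Omega-|\cdot|$ to $\R^d$ by means of a fixed cut-off that equals one near $\{|\xi|\in\spt j\}$. By \eqref{eq:Theta}, $\Omega-|\cdot|\to0$ in $W^{1,\infty}$.

Let $p$ be $j$ or $|j|^2$. The convolution of $\omega\mapsto p(\omega)e^{-it\omega}$ with the Poisson kernel of width $h$ equals $e^{-ht}p(\omega)e^{-it\omega}+o(1)$, uniformly in $\omega$ and $t\geq0$. By the spectral theorem and Lemma~\ref{lem:back},
\[
 e^{-ht}\,\E\jb{g,e^{-it\cA_\eps}p(\cA_\eps)M_\eps^{-1}f}=\frac1\pi\int p(\omega)e^{-it\omega}\jb{g,(\Im\bar R)f}\,d\omega+O(r)+o(1).
\]
We evaluate the integral on the level of symbols, using \eqref{eq:lor}. By Lemma~\ref{lem:G}, the terms $\Im G'$ and $\lambda^{1/7}\fg$ contribute $o(1)$. So does the main term if $|\xi|$ stays away from $\spt j$. Otherwise we substitute $\omega=\Omega(\xi)+hu$. Let $\gamma=1+\sigma(\xi)/2$. By \eqref{eq:Theta}, uniformly in $\xi$ and $ht\leq t_0$, we obtain the symbol
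\[
 p(|\xi|)\Pi(\xi)e^{-it\Omega(\xi)}\frac1\pi\int_\R\frac{\gamma e^{-ihtu}}{u^2+\gamma^2}\,du+o(1)=p(|\xi|)\Pi(\xi)e^{-it\Omega(\xi)-ht\gamma}+o(1).
\]
Thus
\begin{equation}\label{eq:mean}
 \E\jb{g,e^{-it\cA_\eps}p(\cA_\eps)M_\eps^{-1}f}=\jb{g,p(|D|)\Pi(D)S_\eps(t)f}+O(e^{t_0}r)+o(1).
\end{equation}
Here $\Omega$ depends on $r$, but the constant in $O(e^{t_0}r)$ does not. Take $t_0=n$ and $r=e^{-2n}$, and let $n=n(\eps)\to\infty$ slowly enough. This defines $\Omega_\eps$ and turns the error in \eqref{eq:mean} into $o(1)$.

By stationarity, $\E U_\eps(t)\in\PW_a$. So (a) is \eqref{eq:mean} with $p=j$. For (b), we apply \eqref{eq:mean} with $p=|j|^2$ at the times $0$ and $t$. This gives
\[
 \E\|U_\eps(t)-J_\eps g\|_\eps^2=\|Jf\|^2+\|Jg\|^2-2\Re\jb{Jg,JS_\eps(t)f}+o(1),
\]
and it remains to complete the square.
\end{proof}

We turn to the off-diagonal part of the self-consistent equation. By stationarity, $h\E[R^*AR]=e^{ihk\cdot x}\Psi_\omega(D)$ for a symbol $\Psi_\omega$. By \eqref{eq:Kbd} and the contraction principle, there is a unique continuous $\psi$ on $\R^d\setminus\{0\}$ with
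\begin{equation}\label{eq:psi}
 (2\tau+\sigma-ik\cdot\hat\xi)\psi=\Pi\phi\Pi+\cK\psi.
\end{equation}

\begin{proposition}\label{prop:BS}
Uniformly in $\xi$, we have $\frac1{2\pi}\int|j(\omega)|^2\Psi_\omega(\xi)\,d\omega\to|j(|\xi|)|^2\psi(\xi)$.
\end{proposition}
\begin{proof}
Let $Y=\phi+|z|^2\Psi_\omega^\sharp$. By Theorem~\ref{thm:dyson} and \eqref{eq:sharpbd}, $Y\prec1$. The upper right entry in Theorem~\ref{thm:dyson} reads
\[
 (L-\bar zm-\Sigma^*)(\xi+hk)\,\Psi_\omega(\xi)=hY(\xi)\bar R(\xi)+O_\prec(\lambda^{1/7}).
\]
We multiply by $\bar R(\xi+hk)^*$ from the left, and use the adjoint of \eqref{eq:diag} and then \eqref{eq:lor}. Since $\fg(\xi+hk)\leq C\fg(\xi)$ and $h\fg\leq C$, we find
\begin{equation}\label{eq:Psi}
 \Psi_\omega=\mathfrak l\,PYP+O_\prec(\lambda^{1/7}\fg),\qquad\mathfrak l(\omega,\xi)=\frac h{\overline{(\nu-z-\varsigma)(\xi+hk)}\,(\nu-z-\varsigma)(\xi)}.
\end{equation}
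Here $\mathfrak l=0$ unless both $\xi$ and $\xi+hk$ belong to $\cN$. By \eqref{eq:Theta}, $|\mathfrak l|\leq Ch/(\Theta^2+h^2)$ and $\Theta(\omega,\xi+hk)=\Theta(\omega,\xi)+hk\cdot\hat\xi+o(h)$. Substitute $\Theta=hu$ and let $\gamma=\tau+\sigma/2$. Whether we integrate in $\omega$ or in $|\xi|$, the kernel $\mathfrak l$ is bounded in $L^1$ and concentrates at $\omega=|\xi|$, with limiting mass
\begin{equation}\label{eq:mass}
 \int_\R\frac{du}{(u+k\cdot\hat\xi+i\gamma)(u-i\gamma)}=\frac{2\pi}{2\tau+\sigma-ik\cdot\hat\xi}.
\end{equation}

Let $F_\omega=(2\pi)^{-d}\int_\cN\Psi_\omega\,d\xi$. By \eqref{eq:Psi}, $\int_\cN|\Psi_\omega|\prec1$, and $\Psi_\omega\prec\lambda^{1/7}$ outside $\cN$. So \eqref{eq:sharp} and Theorem~\ref{thm:weak} give
\begin{equation}\label{eq:Y}
 Y=\phi+\omega^2Q(F_\omega)+o(1)\quad\text{on }\cN.
\end{equation}
Integrating \eqref{eq:Psi} over $\cN$, we obtain, uniformly in $\omega\in I$,
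\[
 F_\omega=\frac1{(2\pi)^{d-1}}\int_{|\xi|=\omega}\frac{\Pi(\phi+\omega^2Q(F_\omega))\Pi}{2\tau+\sigma-ik\cdot\hat\xi}\,dS+o(1+|F_\omega|).
\]
Without the error term, this is a linear equation in $\mathbb C^{N\times N}$ that depends continuously on $\omega$. For any solution, the integrand solves \eqref{eq:psi} on the sphere $|\xi|=\omega$. So the equation is uniquely solvable, with uniformly bounded inverse. It follows that $F_\omega\to(2\pi)^{1-d}\int_{|\xi|=\omega}\psi\,dS$ uniformly on $I$.

We insert this into \eqref{eq:Y} and integrate \eqref{eq:Psi} against $|j(\omega)|^2d\omega$. The assertion follows from \eqref{eq:mass} and \eqref{eq:psi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $e_\eps(t)=\E\jb{U_\eps(t/h),AU_\eps(t/h)}$. These functions are uniformly bounded. Choose $r$ so small that $1/r\geq a$ and $A=\chi_rA\chi_r$ for small $\eps$. We have
\[
 \int_0^\infty e^{izt}U_\eps(t)\,dt=-i\,j(\cA_\eps)R_\eps f_\eps.
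\]
Since $\int|j(u)-j(\omega)|^2|u-z|^{-2}d\omega\leq C$ for all real $u$, replacing $j(\cA_\eps)$ by $j(\omega)$ causes an error that is bounded in $L^2(d\omega;H)$. Plancherel's theorem and Lemma~\ref{lem:back} therefore give
\[
 \int_0^\infty e^{-2\tau t}e_\eps(t)\,dt=\frac h{2\pi}\int|j(\omega)|^2\,\E\jb{Rf_\eps,ARf_\eps}\,d\omega+O(r)+o(1).
\]
The hypothesis on $(f_\eps)_\eps$ extends to continuous symbols with compact support. By Proposition~\ref{prop:BS}, the first term on the right thus converges to $\int e^{ik\cdot x}\tr(\psi\,dW_0)$. On the other hand, \eqref{eq:rte} yields
\[
 e(t)\coloneqq\int e^{ik\cdot x}\tr(\phi\,dW_t)=\int e^{ik\cdot x}\tr\big(e^{t(ik\cdot\hat\xi+\cK-\sigma)}(\Pi\phi\Pi)\,dW_0\big).
\]
By \eqref{eq:psi}, the limit equals $\int_0^\infty e^{-2\tau t}e(t)\,dt$. Let $r\to0$. As $\tau>0$ is arbitrary, $e_\eps\to e$ weakly* in $L^\infty(0,\infty)$.

It remains to prove asymptotic equicontinuity. Let $0\leq\delta\leq1$ and $g_\eps=e^{-i\delta\Omega_\eps(D)/h}f_\eps$. By Theorem~\ref{thm:A}(b),
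\[
 \E\|U_\eps(\delta/h)-J_\eps g_\eps\|_\eps^2\leq C\delta+o(1).
\]
By stationarity, $e_\eps(t)=\jb{f_\eps,e^{ihk\cdot x}B_t(D)f_\eps}$ with uniformly bounded symbols $B_t$ that do not depend on $f_\eps$. Conservation of energy gives
\[
 e_\eps(t+\delta)=\jb{g_\eps,e^{ihk\cdot x}B_t(D)g_\eps}+O(\delta^{1/2})+o(1).
\]
Passing from $f_\eps$ to $g_\eps$ multiplies $B_t$ by $\exp(i\delta(\Omega_\eps(\xi+hk)-\Omega_\eps(\xi))/h)=1+O(\delta)$. Hence $|e_\eps(t+\delta)-e_\eps(t)|\leq C\delta^{1/2}+o(1)$, uniformly in $t$ and $\delta$. Together with weak* convergence, this yields locally uniform convergence.
\end{proof}

\section{Applications to acoustic waves and to Maxwell's equations}\label{sec:appl}

Replacing $U$ by $M_{\hom}^{1/2}U$ makes the homogenised matrix equal to $1$. This substitution, as well as any linear change of $x$, preserves (A1) and (A2). In the following examples we assume these two conditions.

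\begin{example}
Consider \eqref{eq:wave} with real symmetric $a$. For $U=(\partial_tu,a(\cdot/\eps)\grad u)$ we obtain \eqref{eq:sys} with
\[
 M=\begin{pmatrix}\varrho&0\\0&a^{-1}\end{pmatrix},\qquad L(\xi)=-\begin{pmatrix}0&\xi^T\\\xi&0\end{pmatrix},\qquad M_{\hom}=\begin{pmatrix}\E\varrho&0\\0&a_{\hom}^{-1}\end{pmatrix}.
\]
The nonzero eigenvalues of $M_{\hom}^{-1}L(\xi)$ are $\pm(\xi\cdot a_{\hom}\xi/\E\varrho)^{1/2}$, and they are simple. So we may choose coordinates with $\E\varrho=1$ and $a_{\hom}=1$. Then (A3) and (A4) hold, and Theorems~\ref{thm:A} and \ref{thm:B} apply without any symmetry of the medium.

The projection $\Gamma(0)$ is block diagonal and vanishes on the first component. Hence $X=\diag(X_0,X_1)$ with $\E X_0^2=\int\Cov(\varrho(x),\varrho(0))\,dx$. The range of $\Pi(\xi)$ is spanned by $(1,-\hat\xi)$, and we compute
\[
 \sigma(\xi)=\frac{|S^{d-1}|}{4(2\pi)^{d-1}}\Big(\E X_0^2+\frac1d\,\E|X_1\hat\xi|^2\Big)|\xi|^{d+1}.
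\]
\end{example}

\begin{example}\label{ex:max}
Maxwell's equations in $\R^3$ with permittivity $\mathfrak e$ and permeability $\mathfrak m$ have the form \eqref{eq:sys} with
\[
 M=\diag(\mathfrak e,\mathfrak m),\qquad L(\xi)(U_1,U_2)=(-\xi\times U_2,\xi\times U_1).
\]
Assume that the law of the tensor fields $(\mathfrak e,\mathfrak m)$ is invariant under $O(3)$. Then both homogenised tensors are scalar, and (A3) is a choice of units. Let $\pi(g)=\diag(g,(\det g)g)$. We have $\rge\Pi(\xi)=\{(u,\hat\xi\times u);u\perp\xi\}$. The stabiliser $O(2)$ acts on this space by its standard representation on $\mathbb C^2$, which is irreducible. So (A4) holds, and \eqref{eq:rte} is a transfer equation for the $2\times2$ coherence matrix of polarised light.

The average of $\Pi$ over the unit sphere is $1/3$, and $\sigma$ is radial. Taking the trace in $\cK1=\sigma\Pi$ and averaging over $\hat\xi$, we arrive at the fourth power law
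\[
 \sigma(\xi)=\frac{\E\tr X^2}{18\pi}\,|\xi|^4.
\]
\end{example}

The matrix $X$ may vanish, for instance for a constant medium. It does not vanish in the standard model of a random composite.

\begin{proposition}
In Example~\ref{ex:max}, let $\mathfrak m=1$. Let $\mathfrak e=\mathfrak e_1$ on a union of balls of equal radius centred at the points of a Poisson process of constant positive intensity, and $\mathfrak e=\mathfrak e_0$ elsewhere, with positive numbers $\mathfrak e_0\neq\mathfrak e_1$. Then $\sigma(\xi)>0$ for $\xi\neq0$.
\end{proposition}
\begin{proof}
We work in units with $M_{\hom}=1$. The homogenised permittivity lies between the harmonic and the arithmetic mean of $\mathfrak e$, so $\mathfrak e_1\neq1$. Let $z=0$ and $r=1$. Take a Schwartz function $0\neq f\in\PW_{1/4}$ with vanishing magnetic component. Put $F=\jb{f,T_1f}$ and $u=(1-\Gamma_1b)^{-1}f$. The magnetic component of $u$ vanishes, too.

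Let $O$ be the uncovered set of $M_\eps$. Adding a ball $B_x$ with centre $x$ changes $b,T_1,u$ into $b',T_1',u'$. On the electric component, $b'-b$ is a fixed nonzero multiple of $1_{O\cap B_x}$. We have
\[
 \partial_xF\coloneqq\jb{f,(T_1'-T_1)f}=\jb{u,(b'-b)u}+\jb{(b'-b)u,(\Gamma_1+\Gamma_1T_1'\Gamma_1)(b'-b)u},
\]
and the last term is nonnegative. If $b'\leq b$, we exchange the roles of $b$ and $b'$ and use $\|u-u'\|\leq C\|u'\|_{L^2(O\cap B_x)}$. In either case $\partial_xF$ has a fixed sign and $|\partial_xF|\geq c\|u\|_{L^2(O\cap B_x)}^2$. By Jensen's inequality,
\[
 |\E\,\partial_xF|\geq c\int_{B_x}|\E[1_Ou]|^2.
\]
Since $\Gamma_1$ vanishes on $\PW_1$, we have $\E u=f$ and $\E[M_\eps u]=mf$. Therefore
\[
 (\mathfrak e_0-\mathfrak e_1)\E[1_Ou]=(m-\mathfrak e_1)f\to(1-\mathfrak e_1)f
\]
uniformly. So $|\E\,\partial_xF|\geq ch$ for $x$ in a fixed open set.

For a Poisson process with intensity measure $\mu$, the first term of the Fock space representation \cite[Theorem 1.1]{LP} gives $\Var F\geq\int|\E\,\partial_xF|^2d\mu(x)$. Here $\mu$ is a multiple of $h^{-1}dx$, and so $\Var F\geq ch$. If $X$ were zero, then \eqref{eq:test} and Theorem~\ref{thm:weak}(c) would imply $\Var F=o(h)$.
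\end{proof}

\section{Concluding remarks}

For long waves, a medium of arbitrary contrast is equivalent to a nonlocal medium with weak disorder. The mean of the nonlocal law converges to the homogenised matrix, and its rescaled covariance to the tensor $Q$. These two static quantities determine the transport of the wave on the time scale $\eps^{-d}$.

Some questions remain. Unlike \cite{BG,DGR}, we have not given rates of convergence, nor a differential operator with symbol $\Omega_\eps$. Theorem~\ref{thm:B} concerns the averaged Wigner distribution, and we do not assert self-averaging. Assumptions (A3) and (A4) exclude effective media with several wave speeds or with conical refraction.

\begin{thebibliography}{99}

\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C.~Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.

\bibitem{BCFS} V.~Bach, T.~Chen, J.~Fr\"ohlich, and I.~M.~Sigal. Smooth Feshbach map and operator-theoretic renormalization group methods. \emph{J. Funct. Anal.} 203 (2003).

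\bibitem{BG} A.~Benoit and A.~Gloria. Long-time homogenization and asymptotic ballistic transport of classical waves. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).

\bibitem{BDH} A.~Black, R.~Drogin, and F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint, 2025.

\bibitem{BBLM} S.~Boucheron, O.~Bousquet, G.~Lugosi, and P.~Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} 33 (2005).

\bibitem{But} M.~Butz. \emph{Kinetic Limit for Wave Propagation in a Continuous, Weakly Random Medium}. PhD thesis, Technische Universit\"at M\"unchen, 2015.

\bibitem{Cha} S.~Chandrasekhar. \emph{Radiative Transfer}. Oxford University Press, 1950.

\bibitem{DGO} M.~Duerinckx, A.~Gloria, and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377 (2020).

\bibitem{DGR} M.~Duerinckx, A.~Gloria, and M.~Ruf. A spectral ansatz for the long-time homogenization of the wave equation. \emph{J. \'Ec. polytech. Math.} 11 (2024).

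\bibitem{EE} D.~Eng and L.~Erd\H{o}s. The linear Boltzmann equation as the low density limit of a random Schr\"odinger equation. \emph{Rev. Math. Phys.} 17 (2005).

\bibitem{EY} L.~Erd\H{o}s and H.-T.~Yau. Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation. \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{EYb} L.~Erd\H{o}s and H.-T.~Yau. \emph{A Dynamical Approach to Random Matrix Theory}. American Mathematical Society, 2017.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39 (2011).

\bibitem{LP} G.~Last and M.~D.~Penrose. Poisson process Fock space representation, chaos expansion and covariance inequalities. \emph{Probab. Theory Related Fields} 150 (2011).

\bibitem{LS} J.~Lukkarinen and H.~Spohn. Kinetic limit for wave propagation in a random medium. \emph{Arch. Ration. Mech. Anal.} 183 (2007).

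\bibitem{NS} A.~Naddaf and T.~Spencer. Estimates on the variance of some homogenization problems. Preprint, 1998.

\bibitem{Ray} Lord Rayleigh. On the transmission of light through an atmosphere containing small particles in suspension, and on the origin of the blue of the sky. \emph{Philos. Mag.} 47 (1899).

\bibitem{RPK} L.~Ryzhik, G.~Papanicolaou, and J.~B.~Keller. Transport equations for elastic and other waves in random media. \emph{Wave Motion} 24 (1996).

\bibitem{Spo} H.~Spohn. Derivation of the transport equation for electrons moving through random impurities. \emph{J. Stat. Phys.} 17 (1977).

\bibitem{Ste} E.~M.~Stein. \emph{Harmonic Analysis}. Princeton University Press, 1993.

\bibitem{TK} L.~Tsang and J.~A.~Kong. Scattering of electromagnetic waves from random media with strong permittivity fluctuations. \emph{Radio Sci.} 16 (1981).

\bibitem{W} M.~Waurick. Nonlocal $H$-convergence. \emph{Calc. Var. Partial Differential Equations} 57 (2018).

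\end{thebibliography}

\end{document}
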